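\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\bx{{\mathbf x}}
\def\by{{\mathbf y}}
\def\bu{{\mathbf u}}
\def\bv{{\mathbf v}}
\def\bh{{\mathbf h}}
\def\bp{{\mathbf p}}
\def\bo{{\mathbf 0}}
\DeclareMathOperator{\meas}{meas}

\begin{document}
\title{On general forms in prime variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-singular integral form of degree $d\ge 3$ in $n\ge 2^{d+1}+8$ variables, and suppose that $F$ is in general position with respect to the coordinates. This explicit condition holds on a dense Zariski open set of forms, and every non-singular form acquires it after a general linear substitution. We prove the Hardy--Littlewood formula and the local-global principle for the prime solutions of $F(\bx)=0$. The number of variables is only eleven more than in the theorem of Diao and Wurzinger on integral solutions, and for every $d\ge 4$ it is smaller than in Birch's theorem.
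\end{abstract}

\maketitle

\section{Introduction}

A central question about the circle method is how many variables it needs in order to treat an equation with no special structure. Birch \cite{Birch} counted the integral zeros of a non-singular form of degree $d$ in $n>(d-1)2^d$ variables. Later work for general $d$, such as that of Browning and Prendiville \cite{BP}, lowered this bound without changing its order of magnitude. Recently Diao and Wurzinger \cite{DW} showed that
\begin{align}\label{DWbound}n\ge 2^{d+1}-3\end{align}
is enough. For $d\ge 4$ this is the best result in the literature.

We ask how many additional variables are needed when the solutions are to be prime. For diagonal forms the subject goes back to Vinogradov and Hua \cite{Hua}. For quadratic forms the gap between primes and integers is now small. Liu \cite{Liu} treated general forms in ten variables, Zhao \cite{Zhao} all non-singular forms in nine, Green \cite{Green} general forms in eight, and Pei \cite{Pei} general forms in seven.

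In higher degree the gap has remained very large. The first general theorem, due to Cook and Magyar \cite{CM}, needed a number of variables of tower type in $d$. Yamagishi \cite{Yam} obtained a bound of order $d^54^d$, and Liu and Zhao \cite{LZ} one of order $d^24^d$, by a method that also handles systems. For $d\ge 4$, Diao and Yamagishi \cite{DY} have since reached $24d^42^d$, with Birch's bound as the benchmark. We show that for a general form the gap to \eqref{DWbound} is bounded by an absolute constant.

Let $F\in\Z[x_1,\ldots,x_n]$ be a form of degree $d\ge 3$. Let $V\subseteq\A^n$ be the variety $F=0$, and let $V(\PP)$ be the set of its points with prime coordinates. Throughout the paper we put
\begin{align}\label{definer}r=2^{d+1}+8,\qquad r_1=2^d+3,\qquad r_2=2^d+5,\end{align}
and we assume that $n\ge r$. Write $\A^n=U\oplus W$, where $U$ is spanned by the first $r_1$ coordinate vectors and $W$ by the others. For vectors $\bu,\bv$ we define a form of degree $d-2$ by
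\begin{align*}F_{\bu,\bv}(\bx)=\sum_{1\le i,j\le n}u_iv_j\frac{\partial^2F}{\partial x_i\partial x_j}(\bx),\end{align*}
and we introduce the mixed singular locus
\begin{align*}Z_F=\big\{(\bu,\bv,\bx)\in U\times W\times\A^n:\ \bu\ne\bo,\ \bv\ne\bo,\ \nabla F_{\bu,\bv}(\bx)=\bo\big\}.\end{align*}
We say that $F$ is \emph{in general position} if $Z_F$ is empty or
\begin{align}\label{GP}\dim Z_F\le 2n-r.\end{align}

Our main result is the following local-global principle.

\begin{theorem}\label{theorem1}
Let $F\in\Z[x_1,\ldots,x_n]$ be a non-singular form of degree $d\ge 3$ in general position, where
$$n\ge 2^{d+1}+8.$$
Assume that

(i) $F$ has a zero in $(\Z_p^\times)^n$ for each prime $p$, and

(ii) $F$ has a zero in $(0,1)^n$.

\noindent Then $V(\PP)$ is Zariski dense in $V$.
\end{theorem}

The next result explains the terminology. It shows that \eqref{GP} excludes no non-singular hypersurface, and restricts only the choice of coordinates. Let $V_F^\ast=\{\bx\in\A^n:\nabla F(\bx)=\bo\}$.

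\begin{theorem}\label{theorem2}
Let $d\ge 3$ and $n\ge 2^{d+1}+8$.

(a) The forms in general position make up a non-empty Zariski open subset of the space of forms of degree $d$ in $n$ variables.

(b) Let $F$ be any form of degree $d$ with $n-\dim V_F^\ast\ge 2^{d+1}+8$. Then $F(g\bx)$ is in general position for all $g$ in a non-empty Zariski open subset of $\mathrm{SL}_n$, and hence for a Zariski dense set of $g\in\mathrm{SL}_n(\Z)$.
\end{theorem}

The table compares the numbers of variables in small degrees. Its fourth column gives the better of the bounds of \cite{LZ} and \cite{DY}, in the precise forms recorded in the introduction of \cite{DY}.

\begin{center}
\begin{tabular}{c|c|c|c|c}
$d$ & integers \cite{Birch} & integers \cite{DW} & primes \cite{LZ,DY} & Theorem \ref{theorem1}\\ \hline
3 & 17 & 13 & 4740 & 24\\
4 & 49 & 29 & 37224 & 40\\
5 & 129 & 61 & 246684 & 72\\
6 & 321 & 125 & 1384651 & 136
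\end{tabular}
\end{center}

Theorem \ref{theorem1} falls short of a complete answer in two respects. The results of \cite{LZ,DY} hold for every non-singular form in the given coordinates, whereas we have not been able to remove the hypothesis \eqref{GP}. It fails, for example, for diagonal forms. Moreover, our bound is still exponential in $d$, as is the best known bound for integral solutions.

We now describe the method. It is well known that two applications of Cauchy's inequality remove arbitrary weights from a bilinear sum, and this device underlies the treatment of forms of large off-diagonal rank in \cite{Liu,Yam}. If it is used as a preliminary to the difference argument, it divides the exponent of the final saving by four. We arrange instead that these two applications \emph{are} the first two steps of the dilated van der Corput process of Diao and Wurzinger \cite{DW}. Each of them lowers the degree, removes a factor from the modulus, and removes about half of the weights.

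The price is that each of these steps can move only about half of the coordinates. With the ranges of Browning and Prendiville \cite{BP}, the $i$-th step of the process accounts for $2^{i+1}$ of the variables in \eqref{DWbound}. Halving the number of available coordinates doubles this amount. Since we do so only for $i=1$ and $i=2$, the total loss is about $4+8$, whatever the degree. The remaining steps, and the passage to a measure estimate, follow \cite{DW}. The primes enter the minor arcs only through an exponential sum estimate of Liu and Zhao \cite{LZ}, from which we need no more than a small saving.

Theorem \ref{theorem1} comes from an asymptotic formula. Fix a box
$$\mathfrak B=\prod_{j=1}^n(b_j',b_j''],\qquad 0<b_j'<b_j''<1.$$
For an integer $N$ we define
\begin{align*}N_F(P;N)=\sum_{\substack{\bp\in P\mathfrak B\\ F(\bp)=N}}(\log p_1)\cdots(\log p_n),\end{align*}
where $p_1,\ldots,p_n$ run over primes.

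\begin{theorem}\label{theorem3}
Let $F\in\Z[x_1,\ldots,x_n]$ be a form of degree $d\ge 3$ in general position, where $n\ge 2^{d+1}+8$. For each $A>0$ we have, uniformly in $N$,
\begin{align*}N_F(P;N)=\mathfrak S(N)\,\mathfrak I(NP^{-d})\,P^{n-d}+O\big(P^{n-d}(\log P)^{-A}\big).\end{align*}
The singular series $\mathfrak S$ and the singular integral $\mathfrak I$ are defined in \eqref{defineSI}, and both converge absolutely.
\end{theorem}

Section 2 fixes the notation and Section 3 collects the lemmas on differencing. In Section 4 we bound weighted exponential sums near fractions with suitably factorable denominators. Section 5 turns this bound into a mean value theorem, which is applied to the minor arcs in Section 6. Theorem \ref{theorem2} is proved in Section 7. The singular series and the singular integral are studied in Section 8, and Section 9 contains the proofs of Theorems \ref{theorem3} and \ref{theorem1}.

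\section{Notations}

We write $e(z)=e^{2\pi iz}$, and $|\bx|$ for the maximum norm. The distance from $\alpha$ to the nearest integer is $\|\alpha\|$. The parameter $P$ is large, and $L=\log P$. Implied constants may depend on $F$, $\mathfrak B$ and $A$. Euler's function and the divisor function are denoted by $\phi$ and $\tau$, and $\sum_a^\ast$ indicates a sum over the reduced residues modulo $q$.

For a finitely supported function $f:\Z^n\to\C$ we put
\begin{align*}\Sigma(f)=P^{-n}\sum_{\bx\in\Z^n}f(\bx),\qquad \Delta_{\bh}f(\bx)=f(\bx+\bh)\overline{f(\bx)}.\end{align*}
A \emph{smooth weight} is a smooth function $\omega:\R^n\to\C$ supported in $[-2,2]^n$, each of whose derivatives is bounded in terms of $F$ and the order of the derivative.

For a form $G$ over $\Z$ or $\F_p$, let $c_p(G)$ be the codimension of the variety $\nabla G=\bo$ in $\A^n$ over $\overline{\F}_p$. Thus $c_p(G)=0$ if $G$ vanishes modulo $p$. If $G$ is linear and non-zero modulo $p$, the variety is empty and we set $c_p(G)=n$.

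In Sections 4 and 5, the functions $\lambda_1,\ldots,\lambda_n:\Z\to\C$ are arbitrary, subject to being supported in $[1,P]$ and bounded by $1$ in modulus. We put
\begin{align*}S_\lambda(\alpha)=\sum_{\bx\in\Z^n}\lambda_1(x_1)\cdots\lambda_n(x_n)e\big(\alpha F(\bx)\big).\end{align*}
No implied constant depends on the $\lambda_j$. The generating function for the primes is
\begin{align*}S(\alpha)=\sum_{\bp\in P\mathfrak B}(\log p_1)\cdots(\log p_n)e\big(\alpha F(\bp)\big).\end{align*}

The major arcs $\mathfrak M(Q)$ consist of those $\alpha\in\R/\Z$ for which
$$\|\alpha-a/q\|\le Q/(qP^d)$$
for some coprime $a,q$ with $1\le q\le Q$. Their complement is $\mathfrak m(Q)$.

\section{Lemmas on dilated differencing}

The first lemma is the dilated van der Corput inequality of \cite[Lemma 2.2]{DW}, modified so that only some coordinates are shifted. Any weight attached to the other coordinates then disappears. For $K\subseteq\{1,\ldots,n\}$, let $\Z^K$ be the set of integer vectors supported on $K$.

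\begin{lemma}\label{lemmavdc}
Let $f:\Z^n\to\C$ be supported in $|\bx|\le 2P$. Let $b(\bx)$ be independent of the coordinates in $K$, with $|b(\bx)|\le 1$. If $m$ is a positive integer and $1\le H\le P/m$, then
\begin{align*}|\Sigma(bf)|^2\ll H^{-|K|}\sum_{\substack{\bu\in\Z^K\\ |\bu|<H}}|\Sigma(\Delta_{m\bu}f)|.\end{align*}
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the set of $\bh\in\Z^K$ with $1\le h_j\le H$ for $j\in K$, so that $|\mathcal H|\gg H^{|K|}$. Since $b(\bx+m\bh)=b(\bx)$, we have
\begin{align*}\Sigma(bf)=\frac{1}{P^n|\mathcal H|}\sum_{|\bx|\le 3P}b(\bx)\sum_{\bh\in\mathcal H}f(\bx+m\bh).\end{align*}
Cauchy's inequality gives
\begin{align*}|\Sigma(bf)|^2\ll\frac{1}{P^n|\mathcal H|^2}\sum_{\bx\in\Z^n}\Big|\sum_{\bh\in\mathcal H}f(\bx+m\bh)\Big|^2
=\frac{1}{|\mathcal H|^2}\sum_{\bh,\bh'\in\mathcal H}\Sigma(\Delta_{m(\bh-\bh')}f).\end{align*}
Each difference $\bh-\bh'$ arises at most $|\mathcal H|$ times, and the lemma follows.
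\end{proof}

Suppose that $f(\bx)=\omega(\bx/P)e(\gamma g(\bx))$, where $\omega$ is a smooth weight and $g\in\Z[\bx]$ has degree at most $j$. Let $G$ be the part of $g$ of degree $j$. Then
\begin{align}\label{identity}\Delta_{m\bu}f(\bx)=\omega'(\bx/P)e\big(m\gamma g'(\bx)\big),\end{align}
where
\begin{align*}\omega'(\by)=\omega(\by+m\bu/P)\overline{\omega(\by)},\qquad g'(\bx)=\frac{g(\bx+m\bu)-g(\bx)}{m}.\end{align*}
Here $\omega'$ is again a smooth weight. The polynomial $g'$ has integer coefficients and degree at most $j-1$, and its part of degree $j-1$ is $\bu\cdot\nabla G$.

The next two results are Lemmas 2.3 and 2.4 of \cite{DW}. They rest on Deligne's estimate \cite{Deligne} and on work of Browning and Heath-Brown \cite{BHB}.

\begin{lemma}\label{lemmaprime}
Let $g\in\Z[\bx]$ satisfy $2\le\deg g\le d$, and let $G$ be its leading form. Let $p\ge P$ be a prime with $p\nmid a$, and let $\omega$ be a smooth weight. Then
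\begin{align*}P^{-n}\sum_{\bx\in\Z^n}\omega(\bx/P)e\big(ag(\bx)/p\big)\ll\big(\sqrt p/P\big)^{c_p(G)},\end{align*}
uniformly in the coefficients of $g$.
\end{lemma}

\begin{lemma}\label{lemmadirection}
Let $p>d$, and let $G$ be a form over $\F_p$, possibly zero, of degree $j$ with $3\le j\le d$. For $1\le H<p/2$ we have, uniformly in $G$,
\begin{align*}H^{-n}\sum_{\substack{\bu\in\Z^n\\ |\bu|<H}}H^{-c_p(\bu\cdot\nabla G)}\ll H^{-c_p(G)}.\end{align*}
\end{lemma}

For the first two differences we use the following substitute for Lemma \ref{lemmadirection}. This is where general position enters.

\begin{lemma}\label{lemmamixed}
Let $F$ be in general position, and let $p$ be a sufficiently large prime. If $1\le X\le H_1\le H_2<p/2$, then
\begin{align*}H_1^{-r_1}H_2^{-(n-r_1)}\sum_{\substack{\bu\in U(\Z)\\ 0<|\bu|<H_1}}\ \sum_{\substack{\bv\in W(\Z)\\ 0<|\bv|<H_2}}X^{-c_p(F_{\bu,\bv})}\ll X^{-r}.\end{align*}
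\end{lemma}

\begin{proof}
The pairs with $c_p(F_{\bu,\bv})\ge r$ contribute $O(X^{-r})$. For an integer $c$ with $0\le c<r$, consider
\begin{align*}\mathcal X_c=\big\{(\bu,\bv)\in U\times W:\ \dim\{\bx:\nabla F_{\bu,\bv}(\bx)=\bo\}\ge n-c\big\}.\end{align*}
The equations $\nabla F_{\bu,\bv}(\bx)=\bo$ are homogeneous in $\bx$, so they define a projective scheme over $\Z[\bu,\bv]$. Since $n-c\ge1$, the upper semicontinuity of fibre dimension shows that $\mathcal X_c$ is cut out, in every characteristic, by one fixed finite set of integral polynomials. By B\'ezout's theorem, the sum of the degrees of its components over $\overline{\F}_p$ is $O(1)$.

Let $\mathcal X_c^\circ$ be the open part of $\mathcal X_c$ on which $\bu\ne\bo$ and $\bv\ne\bo$. Above each of its points the fibre of $Z_F$ has dimension at least $n-c$. Hence \eqref{GP} gives
\begin{align*}\dim\mathcal X_c^\circ\le n-(r-c)\end{align*}
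over $\C$, and therefore over $\overline{\F}_p$ for all large $p$.

A variety of dimension $l$ and bounded degree contains $O(\max_{|J|=l}\prod_{j\in J}|A_j|)$ points of a product of finite sets $A_1\times\cdots\times A_n$. This follows by induction on $l$, on slicing each component along a coordinate that is not constant on it. The pairs $(\bu,\bv)$ in our sum are distinct modulo $p$, and neither vector vanishes modulo $p$. Each coordinate ranges over $\gg X$ values. Thus the number of pairs with $c_p(F_{\bu,\bv})=c$ is
$$\ll H_1^{r_1}H_2^{n-r_1}X^{-(r-c)}.$$
We multiply by $X^{-c}$ and sum over $c$.
\end{proof}

\section{A crucial proposition}

From now on, except in Section 7, the form $F$ is in general position. Put
\begin{align*}\theta=\frac{8}{r_2}-\frac{4}{r_1}>0,\qquad T_0=P^{(d+1/8)/r},\end{align*}
and let $1\le T\le T_0$. We aim to save a factor $T^r$ in $S_\lambda(\alpha)$. The ranges of the differences will be
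\begin{align}\label{defineH}H_1=T^{2r/r_1},\qquad H_2=T^{4r/r_2},\qquad H_i=T^{2^i}\quad(i\ge 3).\end{align}
By \eqref{definer} we have $2r/r_1=4+4/r_1$ and $4r/r_2=8-8/r_2$. Also $(4d+\frac12)/r_2\le 25/26$ for $d\ge3$. Consequently
\begin{align}\label{sizeH}H_1H_2=T^{12-\theta},\qquad T^4\le H_1\le H_2\le P^{25/26}.\end{align}

Next we choose the number $k$ of differences and the size $Y$ of the final prime modulus. If $d\ge 4$, then $T^4\le P^{1/2}$. In this case we let $k$ be the largest integer with $2\le k\le d-2$ and $T^{2^k}\le P^{1/2}$, and we put
$$Y=P^2T^{-2^{k+1}}\ge P.$$
If $d=3$, then $\theta=36/143$, and we put
$$k=2,\qquad Y=PT^{-\theta/2}\ge P^{49/50}.$$
In both cases $H_i\le P^{25/26}<Y/2$ for $1\le i\le k$.

\begin{proposition}\label{prop}
Let $q=pm_1\cdots m_k$, where $p$ is a prime with $Y<p\le 2Y$, and the $m_i$ are positive integers with $m_i\le P/H_i$. If $(a,q)=1$ and $\|\alpha-a/q\|\le P^{-d}$, then
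\begin{align*}S_\lambda(\alpha)\ll P^nT^{-r}.\end{align*}
\end{proposition}

\begin{proof}
Write $\alpha=a/q+\beta$ in $\R/\Z$, with $|\beta|\le P^{-d}$. Fix a smooth weight $\omega$ that equals $1$ on $[0,1]^n$. Then $\omega_0(\by)=\omega(\by)e(\beta P^dF(\by))$ is a smooth weight, and
\begin{align*}P^{-n}S_\lambda(\alpha)=\Sigma(\lambda'\lambda''f_0),\end{align*}
where
\begin{align*}\lambda'(\bx)=\prod_{j\le r_1}\lambda_j(x_j),\qquad\lambda''(\bx)=\prod_{j>r_1}\lambda_j(x_j),\qquad f_0(\bx)=\omega_0(\bx/P)e\big(aF(\bx)/q\big).\end{align*}
For $\bu\in U(\Z)$, $\bv\in W(\Z)$ and $\bu_3,\ldots,\bu_k\in\Z^n$, define
\begin{align*}f_1=\Delta_{m_1\bu}f_0,\qquad f_2=\Delta_{m_2\bv}f_1,\qquad f_i=\Delta_{m_i\bu_i}f_{i-1}\quad(3\le i\le k).\end{align*}

We first apply Lemma \ref{lemmavdc} in the coordinates of $U$, with $b=\lambda''$ and $f=\lambda'f_0$. This gives
\begin{align}\label{step1}|P^{-n}S_\lambda(\alpha)|^2\ll H_1^{-r_1}\sum_{\substack{\bu\in U(\Z)\\ |\bu|<H_1}}\big|\Sigma\big((\Delta_{m_1\bu}\lambda')f_1\big)\big|.\end{align}
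The remaining weight $\Delta_{m_1\bu}\lambda'$ does not depend on the coordinates of $W$. A second application, in those coordinates, therefore gives
\begin{align}\label{step2}\big|\Sigma\big((\Delta_{m_1\bu}\lambda')f_1\big)\big|^2\ll H_2^{-(n-r_1)}\sum_{\substack{\bv\in W(\Z)\\ |\bv|<H_2}}|\Sigma(f_2)|.\end{align}
By \eqref{defineH}, the term $\bu=\bo$ contributes $O(T^{-2r})$ to \eqref{step1}. Since $n-r_1\ge r_2$, the term $\bv=\bo$ contributes $O(T^{-4r})$ to \eqref{step2}. By Cauchy's inequality in $\bu$, we arrive at
\begin{align}\label{twosteps}|P^{-n}S_\lambda(\alpha)|^4\ll T^{-4r}+H_1^{-r_1}H_2^{-(n-r_1)}\sum_{\substack{\bu\in U(\Z)\\ 0<|\bu|<H_1}}\ \sum_{\substack{\bv\in W(\Z)\\ 0<|\bv|<H_2}}|\Sigma(f_2)|.\end{align}

The sequences $\lambda_j$ no longer appear. By \eqref{identity} we have
\begin{align*}f_i(\bx)=\omega_i(\bx/P)e\Big(\frac{ag_i(\bx)}{pm_{i+1}\cdots m_k}\Big),\end{align*}
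where $\omega_i$ is a smooth weight and $g_i\in\Z[\bx]$ has degree at most $d-i$. The part $G_i$ of $g_i$ of degree $d-i$ satisfies $G_2=F_{\bu,\bv}$ and $G_i=\bu_i\cdot\nabla G_{i-1}$ for $i\ge3$. We claim that, for every choice of the shifts,
\begin{align}\label{claim}\Sigma(f_i)\ll T^{-2^ic_p(G_i)}\qquad(2\le i\le k).\end{align}

For $d\ge4$ we use the descending induction of \cite[Proposition 2.1]{DW}. Let $i=k$. If $G_k$ vanishes modulo $p$, the claim is trivial. Otherwise $g_k$ has degree $d-k\ge2$, and the claim follows from Lemma \ref{lemmaprime}, because $p\ge P$ and $\sqrt p/P\ll T^{-2^k}$. Now suppose that \eqref{claim} holds for some $i\ge3$. The form $G_{i-1}$ has degree $d-i+1\ge3$. Lemma \ref{lemmavdc}, applied in all $n$ coordinates, and Lemma \ref{lemmadirection} yield
\begin{align*}|\Sigma(f_{i-1})|^2\ll H_i^{-n}\sum_{|\bu_i|<H_i}H_i^{-c_p(\bu_i\cdot\nabla G_{i-1})}\ll H_i^{-c_p(G_{i-1})}.\end{align*}
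This is \eqref{claim} for $i-1$.

For $d=3$ only $i=2$ occurs, and $G_2(\bx)=\boldsymbol\ell\cdot\bx$ for some $\boldsymbol\ell\in\Z^n$. The claim is trivial if $p\mid\boldsymbol\ell$. Otherwise $a\boldsymbol\ell/p$ is at distance at least $1/p$ from $\Z^n$. For any fixed $B>n$, Poisson summation then gives
\begin{align*}\Sigma(f_2)\ll_B\sum_{\bh\in\Z^n}\big(1+P|\bh-a\boldsymbol\ell/p|\big)^{-B}\ll_B(1+P/p)^{-B}\ll_B T^{-B\theta/2}.\end{align*}
The choice $B=8n/\theta$ proves \eqref{claim}.

In all cases, therefore, $\Sigma(f_2)\ll T^{-4c_p(F_{\bu,\bv})}$. By \eqref{sizeH} we may apply Lemma \ref{lemmamixed} with $X=T^4$. It shows that the right-hand side of \eqref{twosteps} is $O(T^{-4r})$, as required.
\end{proof}

\section{A mean value theorem}

The denominators in Proposition \ref{prop} can be as large as
\begin{align*}R=Y\prod_{i=1}^k\frac{P}{H_i}.\end{align*}

\begin{lemma}\label{lemmaR}
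We have $R\ge P^dT^{-(r-\theta)/2}$.
\end{lemma}

\begin{proof}
For $d=3$, \eqref{sizeH} gives $R=P^3T^{-12+\theta/2}$, and $r=24$. For $d\ge4$, put
$$R_j=P^{j+2}T^{-(2^{j+2}+4-\theta)}.$$
Then $R=R_k$ by \eqref{defineH} and \eqref{sizeH}. If $k<j\le d-2$, the choice of $k$ shows that $R_j/R_{j-1}=PT^{-2^{j+1}}<1$. Hence $R\ge R_{d-2}=P^dT^{-r/2+\theta}$, which is more than we need.
\end{proof}

We now show that most $\alpha$ are covered by Proposition \ref{prop}. The argument is that of \cite[Proposition 3.1]{DW}, and is a second moment computation of the kind used in Jutila's circle method \cite{Jutila}. We repeat it because a loss of $P^\varepsilon$ would be too large for our purpose.

\begin{lemma}\label{lemmalarge}
There is a constant $C=C(F)\ge1$ such that, for $1\le T\le T_0$,
\begin{align*}\meas\big\{\alpha\in\R/\Z:\ |S_\lambda(\alpha)|>CP^nT^{-r}\big\}\ll P^{-d}T^{r-\theta}L^{2d+3}.\end{align*}
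\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the set of products $pm_1\cdots m_k$ in which all factors are prime, $Y<p\le2Y$, and $P/(2H_i)<m_i\le P/H_i$. Each $q\in\mathcal Q$ has at most $(k+1)!$ such representations, and $P/H_i\ge P^{1/26}$. The prime number theorem gives $|\mathcal Q|\gg RL^{-k-1}$. Moreover $q\le 2R$ and $\phi(q)\gg R$ for $q\in\mathcal Q$.

Let $\nu(\alpha)$ be the number of reduced fractions $a/q\in\R/\Z$ with $q\in\mathcal Q$ and $\|\alpha-a/q\|\le P^{-d}$. By Proposition \ref{prop}, it is enough to bound the measure of the set on which $\nu$ vanishes. The mean of $\nu$ is
\begin{align*}\widehat\nu(0)=2P^{-d}\sum_{q\in\mathcal Q}\phi(q)\gg P^{-d}R^2L^{-k-1}.\end{align*}
For $h\ne0$, the standard formula for Ramanujan's sum gives
\begin{align*}\sum_{q\in\mathcal Q}\Big|\sideset{}{^\ast}\sum_{a}e(ah/q)\Big|\le\sum_{q\le 2R}\ \sum_{l\mid(q,h)}l\le 2R\tau(|h|).\end{align*}
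Thus $\widehat\nu(h)\ll R\tau(|h|)\min(P^{-d},|h|^{-1})$. Since $\sum_{h\le X}\tau(h)^2\ll X(\log 2X)^3$, it follows that
\begin{align*}\sum_{h\ne0}|\widehat\nu(h)|^2\ll R^2P^{-d}L^3.\end{align*}
By Chebyshev's inequality and Parseval's identity,
\begin{align*}\meas\{\alpha:\nu(\alpha)=0\}\ll P^dR^{-2}L^{2k+5}.\end{align*}
We conclude by using Lemma \ref{lemmaR} and $k\le d-1$.
\end{proof}

The exponent $r-\theta$ is smaller than $r$, so this estimate can be integrated.

\begin{proposition}\label{propmean}
Let $\delta>0$, and let $\mathfrak n\subseteq\R/\Z$ be a measurable set on which $|S_\lambda(\alpha)|\le\delta P^n$. Then
\begin{align*}\int_{\mathfrak n}|S_\lambda(\alpha)|\,d\alpha\ll P^{n-d}\big(\delta^{\theta/r}L^{2d+3}+P^{-1/8}\big).\end{align*}
\end{proposition}

\begin{proof}
We may assume that $\delta\le1$, since $|S_\lambda(\alpha)|\le P^n$ everywhere. The integral equals
\begin{align*}P^n\int_0^\delta\meas\{\alpha\in\mathfrak n:\ |S_\lambda(\alpha)|>yP^n\}\,dy.\end{align*}
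For $y\le CT_0^{-r}=CP^{-d-1/8}$ we bound the measure by $1$. Any larger $y\le 1$ has the shape $CT^{-r}$ with $1\le T\le T_0$. By Lemma \ref{lemmalarge} the measure is then $O(P^{-d}y^{-1+\theta/r}L^{2d+3})$, and the result follows on integrating.
\end{proof}

\section{The minor arcs estimate}

We need one pointwise estimate for the sum over primes.

\begin{lemma}\label{lemmaLZ}
Let $F$ be any non-zero integral form of degree $d$. For $1\le Q\le P^{1/4}$ and $\alpha\in\mathfrak m(Q)$, we have
\begin{align*}S(\alpha)\ll P^nL^{7n}Q^{-1/2^{d+1}}.\end{align*}
\end{lemma}

\begin{proof}
For the corresponding sum with von Mangoldt weights, Liu and Zhao \cite[Lemma 6.9]{LZ}, in the case of a single form, prove the bound $O(P^nL^{7n}Q^{-1/2^d+\varepsilon})$. The terms in which some coordinate is a proper prime power contribute $O(P^{n-1/2}L^n)$.
\end{proof}

Put $\eta=\theta/(2^{d+1}r)$.

\begin{lemma}\label{lemmaminor}
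For $1\le Q\le P^{1/4}$ we have
\begin{align*}\int_{\mathfrak m(Q)}|S(\alpha)|\,d\alpha\ll P^{n-d}L^{8n}Q^{-\eta}.\end{align*}
\end{lemma}

\begin{proof}
Take $\lambda_j(x)=(\log x)/L$ when $x$ is a prime in $(b_j'P,b_j''P]$, and $\lambda_j(x)=0$ otherwise. Then $S=L^nS_\lambda$. By Lemma \ref{lemmaLZ}, Proposition \ref{propmean} applies to $\mathfrak n=\mathfrak m(Q)$ with $\delta\ll L^{6n}Q^{-1/2^{d+1}}$. The lemma follows, since $\theta/r\le1$, $2d+3\le n$ and $P^{-1/8}\le Q^{-\eta}$.
\end{proof}

\section{Geometric considerations}

In this section we prove Theorem \ref{theorem2}. All varieties are taken over $\C$.

\begin{lemma}\label{lemmaopen}
General position is a Zariski open condition on $F$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the space of forms of degree $d$, and let $\mathbf P(U)$ and $\mathbf P(W)$ be the projective spaces of $U$ and $W$. The equations $\nabla F_{\bu,\bv}(\bx)=\bo$ define a closed subset
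$$\mathcal Z\subseteq\mathcal F\times\mathbf P(U)\times\mathbf P(W)\times\A^n.$$
A form $F$ fails to be in general position exactly when the fibre $\mathcal Z_F$ has a component of dimension greater than $2n-r-2$. Every component of $\mathcal Z_F$ is stable under scaling of $\bx$, and so contains a point with $\bx=\bo$.

By Chevalley's semicontinuity theorem, the points of $\mathcal Z$ with $\bx=\bo$ at which the fibre has local dimension greater than $2n-r-2$ form a closed subset of $\mathcal F\times\mathbf P(U)\times\mathbf P(W)$. Its image in $\mathcal F$ is closed, and this image is the set of forms that are not in general position.
\end{proof}

\begin{lemma}\label{lemmageneric}
If $n-\dim V_F^\ast\ge r$, then $F(g\bx)$ is in general position for some $g\in\mathrm{GL}_n$.
\end{lemma}

\begin{proof}
We begin with Birch's device of intersecting with the diagonal. Consider the cone
\begin{align*}Z^\ast=\{(\bu,\bv,\bx)\in\A^{3n}:\ \nabla F_{\bu,\bv}(\bx)=\bo\}.\end{align*}
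By Euler's identity, $\nabla F_{\bu,\bv}(\bx)$ equals $(d-1)(d-2)\nabla F(\bx)$ when $\bu=\bv=\bx$. Thus $Z^\ast$ meets the diagonal, which has codimension $2n$, in a copy of $V_F^\ast$. Every component of $Z^\ast$ passes through the origin, so
\begin{align*}\dim Z^\ast\le 2n+\dim V_F^\ast\le 3n-r.\end{align*}

Now let
\begin{align*}\mathcal Y=\{(g,\bu,\bv,\by)\in\mathrm{GL}_n\times U\times W\times\A^n:\ \bu\ne\bo,\ \bv\ne\bo,\ (g\bu,g\bv,\by)\in Z^\ast\}.\end{align*}
Map $\mathcal Y$ to $Z^\ast\times U\times W$ by recording $(g\bu,g\bv,\by)$, $\bu$ and $\bv$. The vectors $\bu$ and $\bv$ are linearly independent, so each fibre has dimension at most $n^2-2n$. Therefore
\begin{align*}\dim\mathcal Y\le(3n-r)+n+(n^2-2n)=n^2+2n-r.\end{align*}
It follows that the fibre of $\mathcal Y$ above a general $g$ is empty or has dimension at most $2n-r$. Since $(F\circ g)_{\bu,\bv}(\bx)=F_{g\bu,g\bv}(g\bx)$, the substitution $\by=g\bx$ identifies this fibre with $Z_{F\circ g}$.
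\end{proof}

\noindent{\it Proof of Theorem \ref{theorem2}.}
Part (a) follows from Lemma \ref{lemmaopen}, together with Lemma \ref{lemmageneric} applied to any non-singular form. For part (b), multiplying $g$ by a scalar does not change $Z_{F\circ g}$, so the matrix in Lemma \ref{lemmageneric} may be taken in $\mathrm{SL}_n$. By Lemma \ref{lemmaopen}, the suitable $g$ form a non-empty open subset of $\mathrm{SL}_n$. Finally, $\mathrm{SL}_n(\Z)$ is Zariski dense in the irreducible variety $\mathrm{SL}_n$.\qed

\section{The singular series and the singular integral}

For $(a,q)=1$ and $\gamma\in\R$ we put
\begin{align*}E(q,a)=\frac{1}{\phi(q)^n}\sum_{\mathbf b\in((\Z/q\Z)^\times)^n}e\big(aF(\mathbf b)/q\big),\qquad
\upsilon(\gamma)=\int_{\mathfrak B}e\big(\gamma F(\bx)\big)\,d\bx,\end{align*}
and we define
\begin{align}\label{defineSI}\mathfrak S(N)=\sum_{q=1}^\infty\sideset{}{^\ast}\sum_aE(q,a)e(-aN/q),\qquad
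\mathfrak I(t)=\int_{\R}\upsilon(\gamma)e(-\gamma t)\,d\gamma.\end{align}
Let $B>0$ be fixed. The Siegel--Walfisz theorem, with partial summation in one coordinate at a time, gives
\begin{align}\label{SW}S(a/q+\gamma P^{-d})=P^nE(q,a)\upsilon(\gamma)+O_B\big(P^ne^{-c\sqrt L}\big)\end{align}
for $q\le L^B$ and $|\gamma|\le L^B$, where $c=c(B)>0$.

The usual proofs of convergence are not available with so few variables. Following an idea in \cite[Lemma 4.2]{DW}, we deduce convergence from the minor arcs estimate instead.

\begin{lemma}\label{lemmatail}
For $Q\ge1$ we have
\begin{align*}\sum_{q=1}^\infty\sideset{}{^\ast}\sum_a|E(q,a)|\int_{\max(q,\,q|\gamma|)>Q}|\upsilon(\gamma)|\,d\gamma\ll Q^{-\eta/2}.\end{align*}
The series and the integral in \eqref{defineSI} converge absolutely.
\end{lemma}

\begin{proof}
It suffices to treat large $Q$. The left-hand side does not involve $P$, so we may define $P$ by $L^{8n}=Q^{\eta/2}$. Then $Q$ is a fixed power of $L$, and the arcs of $\mathfrak M(2Q)$ are disjoint. Hence the points $a/q+\gamma P^{-d}$ with
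$$Q<\max(q,q|\gamma|)\le 2Q$$
are distinct and lie in $\mathfrak m(Q)$. They form a set of measure $O(Q^2P^{-d})$. By \eqref{SW} and Lemma \ref{lemmaminor}, this range contributes
\begin{align*}\ll P^{d-n}\int_{\mathfrak m(Q)}|S(\alpha)|\,d\alpha+Q^2e^{-c\sqrt L}\ll Q^{-\eta/2}.\end{align*}
Summation over dyadic ranges proves the estimate.

In particular, the product of $\sum_q\sum_a^\ast|E(q,a)|$ and $\int_\R|\upsilon(\gamma)|\,d\gamma$ is finite. Neither factor is zero, so both are finite.
\end{proof}

\begin{lemma}\label{lemmapositive}
If $F$ has a non-singular zero in $(\Z_p^\times)^n$ for every $p$, then $\mathfrak S(0)>0$. If $F$ has a non-singular zero in the interior of $\mathfrak B$, then $\mathfrak I(0)>0$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, $\sum_a^\ast E(q,a)$ is multiplicative in $q$. Lemma \ref{lemmatail} therefore expresses $\mathfrak S(0)$ as an absolutely convergent Euler product. By orthogonality its factor at $p$ is
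\begin{align*}\lim_{l\to\infty}\frac{p^l}{\phi(p^l)^n}\#\big\{\mathbf b\in((\Z/p^l\Z)^\times)^n:\ F(\mathbf b)\equiv0\ ({\rm mod}\ p^l)\big\},\end{align*}
and this is positive by Hensel's lemma.

Since $\upsilon$ is integrable, $\mathfrak I$ is the continuous density of the image under $F$ of Lebesgue measure on $\mathfrak B$. Thus
\begin{align*}\mathfrak I(0)=\lim_{\epsilon\to0^+}\frac{1}{2\epsilon}\meas\{\bx\in\mathfrak B:\ |F(\bx)|\le\epsilon\},\end{align*}
and this is positive by the implicit function theorem.
\end{proof}

\section{Proofs of Theorems \ref{theorem3} and \ref{theorem1}}

\noindent{\it Proof of Theorem \ref{theorem3}.}
Let $Q=L^B$, where $B=2(A+8n)/\eta$. By orthogonality,
\begin{align*}N_F(P;N)=\int_{\mathfrak M(Q)}S(\alpha)e(-\alpha N)\,d\alpha+\int_{\mathfrak m(Q)}S(\alpha)e(-\alpha N)\,d\alpha.\end{align*}
The second integral is $O(P^{n-d}L^{-A})$ by Lemma \ref{lemmaminor}. By \eqref{SW}, the first is
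\begin{align*}P^{n-d}\sum_{q\le Q}\sideset{}{^\ast}\sum_aE(q,a)e(-aN/q)\int_{|\gamma|\le Q/q}\upsilon(\gamma)e(-\gamma NP^{-d})\,d\gamma+O\big(P^{n-d}Q^2e^{-c\sqrt L}\big).\end{align*}
By Lemma \ref{lemmatail}, removing the restrictions on $q$ and $\gamma$ costs $O(P^{n-d}Q^{-\eta/2})$. The main term then becomes $\mathfrak S(N)\mathfrak I(NP^{-d})P^{n-d}$. All the errors are $O(P^{n-d}L^{-A})$, uniformly in $N$.\qed

\medskip

\noindent{\it Proof of Theorem \ref{theorem1}.}
Since $F$ is non-singular, so are the zeros in (i) and (ii). Let $\by\in V(\R)\cap(0,1)^n$, and let $\mathfrak B$ be any box as in Section 1 with $\by$ in its interior. By Theorem \ref{theorem3} and Lemma \ref{lemmapositive}, the set $P\mathfrak B$ meets $V(\PP)$ for all large $P$. On shrinking the box, we obtain points $\bp_i\in V(\PP)$ and numbers $P_i\to\infty$ with $\bp_i/P_i\to\by$.

Suppose that some polynomial vanishes on $V(\PP)$ and is not divisible by $F$. Choose such a polynomial $G$ of least degree, and let $G^\ast$ be its leading form. Dividing the equation $G(\bp_i)=0$ by $P_i^{\deg G}$ and passing to the limit, we find that $G^\ast(\by)=0$. Thus $G^\ast$ vanishes on $V(\R)\cap(0,1)^n$. By (ii), this set is a non-empty real manifold of dimension $n-1$, and so it is Zariski dense in $V$, as $F$ is absolutely irreducible. Hence $F$ divides $G^\ast$. Then $G-G^\ast$ vanishes on $V(\PP)$, is not divisible by $F$, and has smaller degree than $G$. This contradiction shows that $V(\PP)$ is Zariski dense in $V$.\qed

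\end{document}
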